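\documentclass{amsart}
\usepackage[left=1.25in, right=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Sc}{\mathscr{S}}
\newcommand{\Wc}{\mathscr{W}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ol}{\overline}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{Supertransitivity is bounded at every index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every index at least $4$ there is a number $N$ such that an $N$-supertransitive subfactor planar algebra of that index is Temperley-Lieb. One can take $N=125\,\delta^2\log\delta^2$ if the depth is infinite, or if the index $\delta^2$ is an integer. The main step is a Bonnet-Myers theorem for principal graphs. It also proves finite depth for all 2-supertransitive planar algebras of index greater than $4$ with annular multiplicities $*10$, and for an explicit class of planar algebras with 3 dimensional 2-boxes, with no restriction on the 3-boxes.
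\end{abstract}

\maketitle

\section{Introduction}

The standard invariant of a finite index extremal subfactor is a planar algebra $\Sc=\{\Sc_{k,\pm}\}$ \cite{Jon83,JonPA}. It always contains the Temperley-Lieb algebra. Two classification programs start from this fact. One bounds the index $\delta^2$ \cite{Haa94,JMS}. The other adjoins a single generator to Temperley-Lieb and bounds the dimensions of the first few box spaces. For a 2-box generator, Bisch and Jones \cite{BJ00,BJ03} and Bisch, Jones and Liu \cite{BJL} reached $\dim(\Sc_{3,\pm})=14$, and Liu \cite{Liu} treated Yang-Baxter relations.

Both programs meet the question of how late the first generator can appear. Following Jones \cite{Jon12}, call $\Sc$ \emph{$k$-supertransitive} if $\Sc_{k,\pm}$ is spanned by Temperley-Lieb diagrams. Above index 4, the largest known value of $k$ outside Temperley-Lieb is $7$, for the extended Haagerup planar algebra \cite{BMPS}. Whether $k$ is bounded is a basic open problem of the subject, see \cite{Jon12,JMS}.

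Earlier bounds need information about the principal graph. Asaeda and Yasuda \cite{AY} treated Haagerup's family of graphs. Calegari, Morrison and Snyder \cite{CMS} treated the translates of any fixed finite graph. Certain families of unbounded depth were excluded by triple point obstructions \cite{MPPS}. As far as we know, no bound was available at a single index beyond the range of the small index classification. In this paper we obtain one at every index.

\begin{theorem}\label{main}
For every $\delta\geq2$ there is a number $N(\delta)$ such that every $N(\delta)$-supertransitive subfactor planar algebra of index $\delta^2$ is Temperley-Lieb.

More precisely, suppose $\Sc$ has index $\delta^2\geq4$, is $k$-supertransitive, and is not Temperley-Lieb.
\begin{enumerate}
\item If $\Sc$ has infinite depth, then $k<125\,\delta^2\log\delta^2$.
\item If $\Sc$ has finite depth and $\delta^2\in\mathbb{Q}(e^{2\pi i/c})$, then at most $3\delta^2$ primes $p\leq k$ satisfy $p\equiv1 \pmod c$.
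\end{enumerate}
In particular $k<125\,\delta^2\log\delta^2$ whenever $\delta^2$ is an integer or is not a cyclotomic integer.
\end{theorem}

So the principal graph $A_\infty$ can be recognized from the index and one relative commutant. The situation for groups is the opposite, since a free group has proper quotients, finite and infinite, of arbitrarily large girth. We do not obtain a bound independent of the index, and in part (2) our bound depends on $c$ as well as on the size of $\delta$.

Skein theory controls a planar algebra by evaluating all closed diagrams. We use much less, namely the rotation invariance and the quadratic relation of the first new boxes. They give a coupling of the random walks on the principal graph from two nearby vertices. The coupling is contracting, up to an error term. As in Ollivier's Bonnet-Myers theorem for Markov chains \cite{Oll}, contraction bounds the diameter. Terwilliger's diameter bound for bipartite distance-regular graphs \cite{Ter} is the combinatorial model for this argument. The error term is the main difficulty, and we show that high supertransitivity makes it small along any long geodesic. Part (2) is independent of this. It applies Galois theory to Frobenius-Schur indicators, in the spirit of \cite{KSZ,NS}.

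The coupling also works at low supertransitivity. If $\dim(\Sc_{2,\pm})=3$, two real numbers $s,\check s$ measure the imbalance between the traces of the two non-trivial minimal projections, one for each shading. See Notation \ref{skew}.

\begin{theorem}\label{second}
A subfactor planar algebra $\Sc$ has finite depth in each of the following cases.
\begin{enumerate}
\item $\delta>2$, and $\Sc$ is 2-supertransitive with annular multiplicities $*10$.
\item $\dim(\Sc_{2,\pm})=3$ and $\delta^2(s^2+\check s^2)+4\delta s\check s<8$.
\end{enumerate}
\end{theorem}

The first case is that of the Haagerup subfactor. The second does not assume that $\Sc$ is singly generated, nor anything about $\Sc_{3,\pm}$. The constant $8$ is attained by the $Sp(4)$ planar algebra of index 16 in \cite{BJL}, which has infinite depth.

\section{Background}

All planar algebras are subfactor planar algebras in the sense of \cite{Jon12}.

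\subsection{Notation}
We write $tr$ for the unnormalized Markov trace, $\Fc$ for the 1-click rotation, $e$ for the Jones projection in the 2-boxes, and $E_i$ for the cup-cap diagram on the strings $i,i+1$. Put $\delta=q+q^{-1}$, and let $[k]$ be the quantum integer. When $\delta\geq2$ we take $q\geq1$, so that
$$q[k]\leq[k+1]\leq\delta[k],\qquad k\geq1.$$
The Jones-Wenzl projection $f_k$ has trace $[k+1]$. Capping its last string gives $\frac{[k+1]}{[k]}f_{k-1}$. We also use the expansion \cite{FK}
\begin{equation}\label{clasp}
f_k=\sum_{i=0}^{k-1}(-1)^i\frac{[k-i]}{[k]}\,E_iE_{i-1}\cdots E_1\,(1\otimes f_{k-1}).
\end{equation}

\subsection{Paths}
Let $\Gamma$ be the principal graph and $d$ its dimension function. Then $\Gamma$ is connected, bipartite and locally finite, and
$$\sum_{\ep:x\to y}d(y)=\delta\, d(x)$$
for each vertex $x$. In particular $d(y)\geq d(x)/\delta$ for adjacent vertices. Paths are allowed to backtrack. A path $\gamma$ has length $|\gamma|$, endpoint $t(\gamma)$ and reverse $\ol\gamma$. A \emph{geodesic} is a shortest path between its ends.

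We recall the action of $\Sc$ on paths \cite{Jon00,JP,MW}. The vertices of $\Gamma$ are irreducible bimodules. If $X$ is the generating bimodule, then the paths from $x$ to $z$ label an orthonormal basis of $\operatorname{Hom}(z,x\otimes X\otimes\ol X\otimes\cdots)$, where the product starts with $\ol X$ if $x$ is odd. This does not require finite depth. A box $A$, with any numbers of strings at the top and the bottom, acts as $1_x\otimes A$. So it has matrix entries $A(\gamma,\gamma')$, indexed by paths with the same two ends. Products and adjoints are those of matrices. A through string acts as the identity. A cup at a vertex $x$ inserts $\sum_{\ep:x\to y}\sqrt{d(y)/d(x)}\;\ep\ol\ep$.

For paths $\gamma,\gamma'$ from $x$ to $z$, we attach to the loop $\ell=\gamma\ol{\gamma'}$ the number
$$A[\ell]=\sqrt{d(x)d(z)}\,A(\gamma,\gamma').$$
By the formula for a cup, bending or rotating the strings of $A$ only moves the base point of $\ell$ and does not change this number. Moreover $A^*[\ell]$ is the complex conjugate of $A[\ol\ell]$. If $A$ is uncappable, then at any vertex $v$ of a loop we have
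\begin{equation}\label{uncap}
\sum_{\ep:v\to y}\sqrt{d(y)}\;A[\,\cdots\ep\ol\ep\cdots]=0.
\end{equation}

\begin{definition}
Suppose $A$ is a $k$-box, $h$ is a real function on the vertices, and $\eta$ is a path of length at most $k$. We define
$$\langle A,h\rangle_\eta=\sum_{\gamma}A(\eta\gamma,\eta\gamma)\,\frac{d(t(\gamma))}{d(t(\eta))}\,h(t(\gamma)),$$
where $\gamma$ runs over the paths of length $k-|\eta|$ from $t(\eta)$. For a vertex $x$, viewed as a path of length 0, put $M_kh(x)=\langle f_k,h\rangle_x$.
\end{definition}

When $h=1$, this is the $(\eta,\eta)$ entry of $A$ with its last $k-|\eta|$ strings capped on the right. So $M_kh(x)$ is the integral of $h$ against a positive measure of mass $[k+1]$, supported within distance $k$ of $x$. If $C$ acts only on the last $k-|\eta|$ strings, then
\begin{equation}\label{cyclic}
\langle CA,h\rangle_\eta=\langle AC,h\rangle_\eta .
\end{equation}
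We call $h$ \emph{Lipschitz} if its values at adjacent vertices differ by at most 1.

\subsection{The first new boxes}\label{new}
Suppose $\delta\geq2$ and $\Sc$ is not Temperley-Lieb. Let $n$ be the least integer such that $\Sc_{n,+}$ is not spanned by Temperley-Lieb diagrams, and assume $n\geq2$. Let $\Wc_\pm$ be the orthogonal complement of these diagrams in $\Sc_{n,\pm}$. Capping an element of $\Wc_\pm$ gives an $(n-1)$-box orthogonal to Temperley-Lieb, hence zero. So these elements are uncappable. Rotations and adjoints are isometries of $\Wc_+\oplus\Wc_-$. Furthermore
$$\mathbb{C}f_n\oplus\Wc_+=f_n\Sc_{n,+}f_n=\bigoplus_\alpha M_{m_\alpha}(\mathbb{C}),$$
where $\alpha$ runs over the depth $n$ vertices, and $m_\alpha$ is the number of edges from $\alpha$ to the depth $n-1$ vertex. Let $z_\alpha$ be the corresponding central projections.

Take an orthogonal basis $\{T_i\}$ of $\Wc_+$ with $tr(T_iT_i^*)=[n+1]/\dim(\Wc_+)$, and put
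$$G=\sum_iT_iT_i^*.$$
Then $tr(G)=tr(f_n)$, so $G-f_n\in\Wc_+$.

\begin{lemma}\label{G}
We have $G=\sum_\alpha g_\alpha z_\alpha$, where
$$g_\alpha=\frac{1}{\dim(\Wc_+)}\Big(\frac{m_\alpha[n+1]}{d(\alpha)}-1\Big).$$
Moreover $d(\alpha)\geq[n+1]/\delta^2$, $\max g_\alpha\leq\delta^2$, and $\max g_\alpha\leq(\delta^2-1)^2\min g_\alpha$. The same statements hold for $\Wc_-$ and the dual principal graph.
\end{lemma}

\begin{proof}
The sum of $TT^*$ over an orthonormal basis of $f_n\Sc_{n,+}f_n$ does not depend on the basis. Using matrix units, it is $\sum_\alpha\frac{m_\alpha}{d(\alpha)}z_\alpha$. Removing the term $f_n/[n+1]$ gives the formula.

Put $u_\alpha=m_\alpha[n+1]/d(\alpha)$. We have $\delta d(\alpha)\geq m_\alpha[n]\geq m_\alpha[n+1]/\delta$. This gives the bound on $d(\alpha)$, and $u_\alpha\leq\delta^2$. If there is only one $\alpha$, then $G=f_n$. Otherwise $m_\alpha d(\alpha)\leq(1-\delta^{-2})[n+1]$, since $\sum m_\alpha d(\alpha)=[n+1]$. So
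$$(\delta^2-1)^{-1}\leq u_\alpha-1\leq\delta^2-1,$$
and the remaining bounds follow.
\end{proof}

\subsection{Indicators}
Let $\mathcal{C}$ be a unitary fusion category and $A$ an object. The Frobenius-Schur indicator $\nu_k(A)$ is the trace of the rotation on $\operatorname{Hom}(1,A^{\otimes k})$.

\begin{theorem}[Theorem 4.1 in \cite{NS}]\label{NS}
For $k\geq1$,
$$\nu_k(A)=\sum_Zw_Z\theta_Z^k,\qquad w_Z=\frac{d(Z)\dim\operatorname{Hom}_{\mathcal{C}}(Z,A)}{\dim(\mathcal{C})},$$
where $Z$ runs over the simple objects of the Drinfeld center and $\theta_Z$ is the twist.
\end{theorem}

The $\theta_Z$ are roots of unity by Vafa's theorem \cite{Eti}. We have $\sum w_Z=d(A)$, because the object of the center induced from $A$ has dimension $d(A)\dim(\mathcal{C})$. The dimensions in $\mathcal{C}$ are cyclotomic integers \cite{ENO}, so the same holds for the index of a finite depth planar algebra.

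\section{Finite depth}\label{finite}

We keep the notation of Section \ref{new}, and assume $n\geq3$ until Notation \ref{skew}. First we use the $T_i$ to compare two averages of a Lipschitz function. Then we compute the difference of these averages with $f_n$ in place of $G$. Comparing the two results bounds the length of a geodesic on which $G-f_n$ contributes little. Put
$$\sigma=\frac{[n+1]}{[3]},\qquad \kappa=\frac{[n-1]+[n-3]}{[n+1]}\geq\delta^{-2}.$$

In the next two lemmas, $\eta=\ep\ep'$ is a path $x\to y\to x'$ with $x$ even and $x'\neq x$. Note that $f_2(\eta,\eta)=1$, so $\langle G,1\rangle_\eta=\langle f_n,1\rangle_\eta=\sigma$.

\begin{lemma}\label{coupling}
If $h$ is Lipschitz, then $|\langle G,h\rangle_\eta-\langle G,h\rangle_{\ol\eta}|\leq2\sigma$.
\end{lemma}

\begin{proof}
For a loop $\ell$ of length $2n$ with vertices $\ell_0,\ell_1,\dots$ and $\ell_0$ even, put $\pi(\ell)=\sum_i|T_i[\ell]|^2$. This does not depend on the choice of the $T_i$. Since $\Fc^2$ and the adjoint are isometries of $\Wc_+$, the weight $\pi$ is unchanged by reversing $\ell$, or by moving its base point two steps. Expanding $G=\sum T_iT_i^*$, we have
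$$\langle G,h\rangle_\eta=\frac{1}{d(x)d(x')}\sum_\ell\pi(\ell)h(\ell_n),$$
where $\ell$ runs over the loops starting with $\eta$. Reading these loops backwards from $\ell_2$ gives all the loops starting with $\ol\eta$. So $\langle G,h\rangle_{\ol\eta}$ is the same sum with $h(\ell_{n+2})$ in place of $h(\ell_n)$. These two values differ by at most 2, and the total weight is $\langle G,1\rangle_\eta=\sigma$.
\end{proof}

\begin{lemma}\label{gradient}
Put $B=\frac{1}{[n-1]}\sum_k[k]M_{k-1}$, where $k=n-1,n-3,\dots$ and $k\geq1$. Then
$$\langle f_n,h\rangle_\eta-\langle f_n,h\rangle_{\ol\eta}=Bh(x')-Bh(x).$$
\end{lemma}

\begin{proof}
For an edge $\phi:u\to v$, put $a_k(\phi)=\langle f_k,h\rangle_\phi$. Substitute \eqref{clasp}. The terms with $i\geq2$ vanish by \eqref{cyclic}, since $(1\otimes f_{k-1})E_i=0$. The term $i=0$ gives $M_{k-1}h(v)$. In the term $i=1$ the second edge of the path must be $\ol\phi$, and the entry of $E_1$ is $d(v)/d(u)$. So
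\begin{equation}\label{rec}
[k]a_k(\phi)=[k]M_{k-1}h(v)-[k-1]a_{k-1}(\ol\phi),
\end{equation}
where the last term is absent for $k=1$.

Now substitute \eqref{clasp} in $\langle f_n,h\rangle_\eta$. The terms with $i\geq3$ vanish by \eqref{cyclic}, and the term $i=1$ vanishes because $x\neq x'$. The term $i=0$ is $a_{n-1}(\ep')$. The term $i=2$ is
$$\frac{[n-2]}{[n]}\sum_\gamma f_{n-1}(\ol\ep\ep\gamma,\;\ep'\ol{\ep'}\gamma)\,\frac{d(t(\gamma))\,h(t(\gamma))}{\sqrt{d(x)d(x')}},$$
where $\gamma$ runs over the paths of length $n-3$ from $y$. The matrix of $f_{n-1}$ is real and symmetric, so this term is the same for $\eta$ and $\ol\eta$. Therefore the left side of the lemma is $c_{n-1}$, where $c_k=a_k(\ep')-a_k(\ol\ep)$.

Apply \eqref{rec} twice. The two terms $M_{k-2}h(y)$ cancel, and we obtain
$$[k]c_k=[k]\big(M_{k-1}h(x')-M_{k-1}h(x)\big)+[k-2]c_{k-2},$$
where the last term is absent for $k\leq2$. The lemma follows by induction.
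\end{proof}

\begin{lemma}\label{myers}
Suppose $0\leq\tau<\kappa$. Take a geodesic $x_0,x_1,\dots,x_L$ with $x_0,x_L$ even, and put $h=\dist(x_0,\cdot)$. Suppose that $|\langle G-f_n,h\rangle_\eta|\leq\tau\sigma$ for each segment $\eta=x_{2i}x_{2i+1}x_{2i+2}$ and its reverse. Then
$$L\leq\frac{2(n-2)(1+\kappa)}{\kappa-\tau}.$$
\end{lemma}

\begin{proof}
The operator $B$ integrates against a positive measure supported within distance $n-2$. Its mass $\beta$ is constant, and $\beta\geq[n-1]$. Since $[3][n-1]=[n+1]+[n-1]+[n-3]$, we have $\beta\geq(1+\kappa)\sigma$. By Lemmas \ref{coupling} and \ref{gradient},
$$Bh(x_{2i+2})-Bh(x_{2i})\leq2(1+\tau)\sigma\leq2\beta\,\frac{1+\tau}{1+\kappa}.$$
On the other hand $|Bh-\beta h|\leq(n-2)\beta$. Summing over $i$, we get
$$L-2(n-2)\leq L\,\frac{1+\tau}{1+\kappa}.\qedhere$$
\end{proof}

For a path $\gamma$ of positive length, let $b(\gamma)$ be the increment of $h$ along its last edge. If $A\in\Wc_+$, then a function of the second to last vertex contributes nothing to $\langle A,h\rangle_\eta$, because $A$ is uncappable. So for $|\eta|=2$ we have
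\begin{equation}\label{increment}
\langle A,h\rangle_\eta=\sum_\gamma A(\eta\gamma,\eta\gamma)\,\frac{d(t(\gamma))}{d(t(\eta))}\,b(\gamma),
\end{equation}
and $|b|\leq1$ when $h$ is Lipschitz.

\begin{theorem}\label{balanced}
Suppose $\delta\geq2$, $n\geq3$ and $\tau=\max_\alpha|g_\alpha-1|<\kappa$. Then the depth of $\Gamma$ is at most $1+2(n-2)(1+\kappa)/(\kappa-\tau)$.
\end{theorem}

\begin{proof}
We have $-\tau f_n\leq G-f_n\leq\tau f_n$. By \eqref{increment}, $|\langle G-f_n,h\rangle_\eta|\leq\tau\langle f_n,1\rangle_\eta=\tau\sigma$. Apply Lemma \ref{myers} to the geodesics from the root.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second} (1)]
Annular multiplicities $*10$ means that $\dim(\Wc_+)=1$ and that $\Sc_{n+1,+}$ contains no further low weight vector. So there are two depth $n$ vertices. Let $r\geq1$ be the ratio of their dimensions. By Theorem 5.1.11 in \cite{Jon12}, $n$ is even and, after passing to the dual if necessary,
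$$r+\frac1r=2+\frac{2+\omega+\omega^{-1}}{[n][n+2]}$$
for a root of unity $\omega$. Since $[n][n+2]=[n+1]^2-1$, we get $r-1\leq2/([n+1]-1)$. By Lemma \ref{G}, the $g_\alpha$ are $r$ and $1/r$. Since $n\geq4$, we have $\kappa\geq4/[n+1]>r-1$. So Theorem \ref{balanced} applies.
\end{proof}

We now turn to $n=2$, where $\delta$ may be less than 2.

\begin{notation}\label{skew}
Suppose $\dim(\Sc_{2,\pm})=3$. Let $R\in\Sc_{2,+}$ be uncappable and self-adjoint with $tr(R^2)=\delta^2-1$. Its contragredient is $\pm R$. Put $\check R=\Fc(R)$ if the sign is $+$, and $\check R=i\Fc(R)$ otherwise. Then $\check R$ is self-adjoint, and we define $s,\check s$ by
$$R^2=f_2+sR,\qquad\check R^2=f_2+\check s\check R.$$
If the two minimal projections under $f_2$ have traces $a$ and $b$, then $s^2=(b-a)^2/ab$. If the sign is $-$, then $tr(R^3)=tr(\check R^3)=0$, so $s=\check s=0$.
\end{notation}

The following result contains Theorem \ref{second} (2).

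\begin{theorem}\label{twobox}
Suppose $\dim(\Sc_{2,\pm})=3$ and
$$K=2-\tfrac14\big(\delta^2(s^2+\check s^2)+4\delta s\check s\big)>0.$$
Then the depth of $\Gamma$ is at most $\delta^2\big(4+\max(s^2,\check s^2)\big)/2K$.
\end{theorem}

\begin{proof}
Take $U=R-\frac s2\,id-\frac{\check s}2\,\delta e$. Then $\Fc(U)=\Fc(R)-\frac{\check s}2\,id-\frac s2\,\delta e$, so
$$UU^*=c_+f_2+t_+e,\qquad\Fc(U)^*\Fc(U)=c_-f_2+t_-e,$$
where
$$c_+=1+\frac{s^2}4,\quad t_+=\frac{(s+\delta\check s)^2}4,\quad c_-=1+\frac{\check s^2}4,\quad t_-=\frac{(\check s+\delta s)^2}4.$$
Note that $K=c_++c_--t_+-t_-$. Put $w=tr(UU^*)=c_\pm\delta^2-(c_\pm-t_\pm)$.

Let $h$ be the distance from the root, and let $\ep:x\to y$ be an edge with $x$ even. Give each loop $\ell$ of length 4 starting with $\ep$ the weight $|U[\ell]|^2/d(x)d(y)$. The weighted sum of $h(\ell_2)$ is $\langle UU^*,h\rangle_\ep$, and that of $h(\ell_3)$ is $\langle\Fc(U)^*\Fc(U),h\rangle_{\ol\ep}$. The total weight is $w/\delta$, so these two numbers differ by at most $w/\delta$.

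Put $\Phi(v)=c\,(\delta M_1h(v)-\delta^2h(v))$, where $c=c_+$ for odd $v$ and $c=c_-$ for even $v$. Since $\langle id,h\rangle_\ep=M_1h(y)$ and $\langle e,h\rangle_\ep=h(x)/\delta$, we have
\begin{align*}
\delta\langle UU^*,h\rangle_\ep&=\Phi(y)+wh(y)+(c_+-t_+)(h(y)-h(x)),\\
\delta\langle\Fc(U)^*\Fc(U),h\rangle_{\ol\ep}&=\Phi(x)+wh(x)+(c_--t_-)(h(x)-h(y)).
\end{align*}
Therefore
$$\big|\Phi(y)-\Phi(x)+(w+K)(h(y)-h(x))\big|\leq w.$$
So $\Phi$ drops by at least $K$ at each step of a geodesic from the root. The bound follows from $|\Phi|\leq\delta^2\max(c_+,c_-)$.
\end{proof}

\begin{remark}
If $R$ is not self-contragredient, as in Liu's family \cite{Liu}, then the depth is at most $\delta^2$. For the $Sp(4)$ planar algebra of \cite{BJL} with $\delta=4$, the traces are $5$ and $10$, and $\check s=-s$. So $s^2=\frac12$ and $K=0$.
\end{remark}

\section{Supertransitivity}

In general $G$ is far from $f_n$, and Theorem \ref{balanced} does not apply. We will show that $\langle G-f_n,h\rangle_\eta$ is still small, unless dimensions near $\eta$ grow almost as fast as in Temperley-Lieb. Such growth needs chains of vertices of valency two, and these cannot occur near the middle of a long geodesic. This proves part (1) of Theorem \ref{main}. Then we prove part (2).

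In the next three lemmas we assume $\delta^2\geq5$ and $n\geq4$, and put
$$m=\lfloor n/2\rfloor,\qquad\lambda=1-\delta^{-2}.$$
Note that $q^2>2$ and $\lambda q>1$.

\begin{lemma}\label{error}
Suppose $x$ is an even vertex, and $d(v)\leq p\,[m+1]\,d(x)$ for all $v$ within distance $m$ of $x$. Let $\eta$ be a path of length 2 from $x$ to $x'\neq x$, and let $h$ be Lipschitz. Then
$$|\langle G-f_n,h\rangle_\eta|\leq2\delta^2\sqrt p\;\sigma.$$
\end{lemma}

\begin{proof}
Put $A=G-f_n$ and $j=n-m\geq m$. For paths $\alpha,\alpha'$ of length $m$ from $x$ to a vertex $v$, define
$$D_v(\alpha,\alpha')=\sum_\beta A(\alpha\beta,\alpha'\beta)\,\frac{d(t(\beta))}{d(v)}\,b(\beta),$$
where $\beta$ runs over the paths of length $j$ from $v$. The matrix $D_v$ is self-adjoint, and $D_v=f_mD_vf_m$. So $|D_v(\alpha,\alpha)|\leq\|D_v\|f_m(\alpha,\alpha)$. By \eqref{increment},
\begin{equation}\label{err1}
|\langle A,h\rangle_\eta|\leq\max_v\|D_v\|\cdot\langle f_m,1\rangle_\eta=\max_v\|D_v\|\cdot\frac{[m+1]}{[3]}.
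\end{equation}

To estimate $D_v$, we turn $A$ on its side. Let $A'$ be the box obtained by bending the first $m$ top strings and the first $m$ bottom strings of $A$ to the bottom, and the other $2j$ strings to the top. Then $A'^*A'$ is a positive $2m$-box under $f_{2m}$, and by Lemma \ref{G}
$$tr(A'^*A')=tr(G^2)-[n+1]\leq\delta^2[n+1].$$
A minimal projection under $f_{2m}$ has trace at least $[n+1]/\delta^2$. This is Lemma \ref{G} if $2m=n$, and the trace is $[n]$ if $2m=n-1$. So $\|A'\|\leq\delta^2$.

Evaluating $A$ and $A'$ on the same loop, we have
$$d(v)\,A'(\beta\ol\beta,\ol\alpha\alpha')=\sqrt{d(x)d(t(\beta))}\;A(\alpha\beta,\alpha'\beta).$$
Take $\xi=\sum_\beta\sqrt{d(t(\beta))/d(v)}\;b(\beta)\;\beta\ol\beta$. Then $D_v(\alpha,\alpha')$ is $\sqrt{d(v)/d(x)}$ times the conjugate of the coefficient of $\ol\alpha\alpha'$ in $A'^*\xi$. Since $A$ is uncappable, $A'^*=A'^*(f_j\otimes1)$. Moreover
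$$\|(f_j\otimes1)\xi\|^2=\sum_\beta f_j(\beta,\beta)\,\frac{d(t(\beta))}{d(v)}\,b(\beta)^2\leq[j+1].$$
Therefore
$$\|D_v\|^2\leq\sum_{\alpha,\alpha'}|D_v(\alpha,\alpha')|^2\leq\frac{d(v)}{d(x)}\,\delta^4[j+1]\leq p\,\delta^4[j+1]^2.$$
Finally
$$[j+1][m+1]=[n+1]+[n-1]+\cdots+[j-m+1]\leq\frac{[n+1]}{1-q^{-2}}\leq2[n+1].$$
Substituting in \eqref{err1} proves the lemma.
\end{proof}

\begin{lemma}\label{chain}
There is no geodesic of length at least $n+1$ whose last six vertices $y_0,\dots,y_5$ satisfy the following two conditions: $y_1,\dots,y_4$ have valency two, and $d(y_{i+1})\geq\lambda q\,d(y_i)$ for $0\leq i\leq3$.
\end{lemma}

\begin{proof}
Suppose there is one. Let $x$ be its vertex $n$ steps before $y_4$. We assume that $x$ is even. If it is odd, we use $\Wc_-$ in place of $\Wc_+$.

Every path of length $n$ from $x$ to $y_4$ is a geodesic, so $f_n$ acts as the identity on the span $H$ of these paths. None of them passes through $y_5$, since $\dist(x,y_5)=n+1$. So they all end with $y_2y_3y_4$.

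Write $d_i=d(y_i)$, and denote a path in the chain by its indices. Take $T\in\Wc_+$ and paths $\gamma,\gamma'$ of length $n-2$ from $x$ to $y_2$. Applying \eqref{uncap} once at $y_3$, twice at $y_2$ and once at $y_1$, we get
\begin{align*}
T[\gamma\,(23432)\,\ol{\gamma'}]&=-\sqrt{\frac{d_2}{d_4}}\;T[\gamma\,(23232)\,\ol{\gamma'}]\\
&=-\sqrt{\frac{d_2}{d_4}}\,\frac{d_1}{d_3}\;T[\gamma\,(21212)\,\ol{\gamma'}]
=\sqrt{\frac{d_0}{d_4}}\,\frac{d_1}{d_3}\;T[\gamma\,(21012)\,\ol{\gamma'}].
\end{align*}
In terms of matrix entries,
$$T\big(\gamma(234),\gamma'(234)\big)=c\,T\big(\gamma(210),\gamma'(210)\big),\qquad c=\frac{d_0d_1}{d_3d_4}\leq(\lambda q)^{-6}.$$
So the matrix of $T$ on $H$ is $c$ times that of $PTP$, where $P$ is the projection onto the span of the paths $\gamma(210)$. Since $\sum_iPT_iPT_i^*P\leq PGP$, we obtain $\min g_\alpha\leq c^2\max g_\alpha$. By Lemma \ref{G}, this gives $(\lambda q)^6\leq\delta^2-1$. But
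$$\frac{(\lambda q)^6}{\delta^2-1}=\lambda^6\cdot q^4\cdot\frac{q^2}{q^2+1+q^{-2}}$$
is increasing in $\delta$, and exceeds $1.17$ at $\delta^2=5$. This is a contradiction.
\end{proof}

\begin{lemma}\label{growth}
Suppose $x$ lies on a geodesic between two vertices $u,u'$, at distance at least $n+m$ from both. Then every vertex $v$ within distance $m$ of $x$ satisfies
$$d(v)\leq\lambda^{m/10-1}\,[m+1]\,d(x).$$
\end{lemma}

\begin{proof}
Take a geodesic $x=x_0,\dots,x_l=v$, where $l\leq m$. Step $i$ goes from $x_i$ to $x_{i+1}$. Put $r_i=d(x_{i+1})/d(x_i)$ and $\rho_i=[i+2]/[i+1]$. We have $r_0\leq\delta=\rho_0$, and $r_i\leq\delta-1/r_{i-1}$, while $\rho_i=\delta-1/\rho_{i-1}$. So $r_i\leq\rho_i$ for all $i$. If $i\geq1$ and $x_i$ has valency at least three, then the extra edge improves this to $r_i\leq\rho_i-1/\delta\leq\lambda\rho_i$.

Call step $i$ \emph{slow} if $r_i\leq\lambda\rho_i$, and let $k$ be the number of slow steps. Then
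\begin{equation}\label{slow}
d(v)\leq\lambda^k[l+1]\,d(x).
\end{equation}
Removing step 0 and the slow steps leaves at most $k+1$ runs of consecutive steps. Each step in a run starts at a vertex of valency two and has $r_i>\lambda q$.

Consider $h=\dist(u,\cdot)$. It changes by $\pm1$ at each step, and its only local minimum is $u$. So along a run it first increases and then decreases. It cannot increase five times in a run, since these five steps would end a geodesic from $u$ forbidden by Lemma \ref{chain}. Hence $h$ increases in at most $5(k+1)$ of the $l$ steps, and
$$\dist(u,v)\leq\dist(u,x)-l+10(k+1).$$
The same holds for $u'$. Adding the two inequalities and using
$$\dist(u,v)+\dist(u',v)\geq\dist(u,u')=\dist(u,x)+\dist(u',x),$$
we get $k\geq l/10-1$. Also $[l+1]\leq q^{l-m}[m+1]\leq\lambda^{m-l}[m+1]$. The lemma now follows from \eqref{slow}.
\end{proof}

\begin{theorem}\label{depth}
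Suppose $\delta^2\geq5$ and $n-1\geq125\,\delta^2\log\delta^2$. Then the depth of $\Gamma$ is at most $6n\delta^2$.
\end{theorem}

\begin{proof}
We have $m\geq(n-1)/2\geq60\,\delta^2\log\delta^2+10$. Since $\lambda\leq\exp(-\delta^{-2})$, this gives $\lambda^{m/10-1}\leq\delta^{-12}$.

Take a geodesic of length $L>3n+2$. It contains a segment of length at least $L-3n-2$, with even ends, whose vertices are at distance at least $n+m$ from both ends of the geodesic. By Lemmas \ref{growth} and \ref{error}, for every Lipschitz $h$ we have
$$|\langle G-f_n,h\rangle_\eta|\leq2\delta^{-4}\sigma\leq\tfrac12\kappa\,\sigma$$
on the pieces $\eta$ of length 2 of this segment with even ends, in either direction. By Lemma \ref{myers} with $\tau=\kappa/2$,
$$L-3n-2\leq4(n-2)(1+\kappa^{-1})\leq4(n-2)(1+\delta^2).$$
So $L\leq(4\delta^2+7)n\leq6n\delta^2$.
\end{proof}

It remains to treat finite depth.

\begin{theorem}\label{primes}
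Suppose $\Sc$ has finite depth, $\delta\geq2$, and $\delta^2$ lies in $F=\mathbb{Q}(e^{2\pi i/c})$. If $\Sc$ is $k$-supertransitive, then at most $3\delta^2$ primes $p\leq k$ satisfy $p\equiv1\pmod c$.
\end{theorem}

\begin{proof}
Let $\mathcal{P}$ be the set of these primes, which we may assume is not empty. Let $\mathcal{C}$ be the even part of $\Sc$, and take $A=X\otimes\ol X$. Then $\operatorname{Hom}(1,A^{\otimes j})=\Sc_{j,+}$, and the rotation is $\Fc^2$. For $j\leq k$ it permutes the basis of Temperley-Lieb diagrams. Each diagram has a cap joining two adjacent points, so a fixed diagram consists of $j$ such caps. Therefore
$$\nu_1(A)=1,\qquad\nu_j(A)=2\quad\text{for }2\leq j\leq k.$$

The dimensions of the even vertices form an eigenvector of an integer matrix for the simple eigenvalue $\delta^2$, with entry 1 at the root. So they lie in $F$, and so do the weights $w_Z$ of Theorem \ref{NS}. For an algebraic number $u$, let $a(u)$ be the average of its conjugates over $F$. The map $a$ is $F$-linear. Applying it to $\nu_p(A)-\nu_1(A)=1$ and summing over $\mathcal{P}$, we get
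$$|\mathcal{P}|=\sum_Zw_Z\sum_{p\in\mathcal{P}}\big(a(\theta_Z^p)-a(\theta_Z)\big).$$
Since $w_Z\geq0$ and $\sum w_Z=\delta^2$, it suffices to show that
\begin{equation}\label{three}
\sum_{p\in\mathcal{P}}|a(\theta^p)-a(\theta)|\leq3
\end{equation}
for every root of unity $\theta$.

Write $\theta=\theta'\theta''$, where the order of $\theta'$ divides a power of $c$ and the order $r$ of $\theta''$ is prime to $c$. The Galois group of $F(\theta)$ over $F$ is the product of that of $F(\theta')$ and $(\mathbb{Z}/r)^\times$. So $a(\theta)=a(\theta')\mu(r)/\varphi(r)$, where $\mu$ and $\varphi$ are the M\"obius and Euler functions. For $p\in\mathcal{P}$, the numbers $\theta'^p$ and $\theta'$ are conjugate over $F$. Hence $a(\theta^p)=a(\theta)$ if $p\nmid r$, and
$$|a(\theta^p)-a(\theta)|\leq\frac1{\varphi(r/p)}+\frac1{\varphi(r)}\qquad\text{if }p\mid r.$$
Suppose that $t\geq1$ primes of $\mathcal{P}$ divide $r$. Then $\varphi(r)\geq t!$ and $\varphi(r/p)\geq(t-1)!$. So the sum in \eqref{three} is at most $(t+1)/(t-1)!\leq3$.
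\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $4\leq\delta^2<5$, then $k\leq7$ by the classification of subfactors of index less than 5 \cite{JMS}. For $\delta^2\geq5$, part (1) follows from Theorem \ref{depth}, since $k\leq n-1$. Part (2) is Theorem \ref{primes}.

If $\delta^2$ is not a cyclotomic integer, then the depth is infinite and part (1) applies. Otherwise we fix $c$ with $\delta^2\in\mathbb{Q}(e^{2\pi i/c})$. By Dirichlet's theorem, part (2) bounds $k$ in terms of $\delta$ and $c$. This proves the existence of $N(\delta)$.

If $\delta^2\geq5$ is an integer, we can take $c=1$. For $y=125\,\delta^2\log\delta^2$, there are at least $y/\log y\geq25\delta^2$ primes up to $y$. So $k<y$ in the finite depth case as well.
\end{proof}

\begin{corollary}
Let $N\geq4$ and $k\geq125N\log N$ be integers.
\begin{enumerate}
\item The subfactor of a complex Hadamard matrix of order $N$ has principal graph $A_\infty$ if and only if its $k$-box space has dimension $\frac1{k+1}\binom{2k}k$. These matrices form an open subset of the complex Hadamard matrices of order $N$.
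\item Every proper closed quantum subgroup of the quantum permutation group $S_N^+$ has more fixed vectors in $(\mathbb{C}^N)^{\otimes k}$ than $S_N^+$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) The subfactor is irreducible of index $N$, so Theorem \ref{main} applies. By Ocneanu compactness \cite{JS}, its $k$-box space is the solution space of a finite linear system depending continuously on the matrix. So the dimension is upper semicontinuous, and it is never less than that of Temperley-Lieb.

(2) Suppose the fixed vectors in degree $k$ agree. Then they agree in all lower degrees, so the quantum subgroup acts transitively. Its spaces of fixed vectors form a $k$-supertransitive subfactor planar algebra of index $N$ \cite{Ban}. By Theorem \ref{main} this is Temperley-Lieb, so the quantum subgroup is $S_N^+$ by Tannaka-Krein duality.
\end{proof}

\end{document}
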